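\documentclass[a4paper,UKenglish,cleveref,autoref,thm-restate]{lipics-v2021}
\hideLIPIcs
\nolinenumbers

\title{Fitting Metrics with Minimum Disagreements within a Constant Factor}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\maketitle

\begin{abstract}
The $L_0$ Fitting Metrics problem, also known as Metric Violation Distance, asks for the fewest entries of a distance matrix that must be changed to obtain a metric.
The best known approximation factor was logarithmic, and it was open whether a constant is possible.
We give a deterministic $5$ approximation. The problem is APX-Hard, so only the constant can be improved.

The algorithm solves one linear program and does no rounding. We prove that every metric closest to the input in $L_1$ has at most $5$ times the optimal number of disagreements.
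The same metric is a $5$ approximation for all concave losses simultaneously, and the constant in this statement cannot be smaller than $4$.
The analysis rests on a maximum entropy solution of the dual program.

The result extends to asymmetric distances, which gives a $5$ approximation for Transitivity Editing.
By a separate combinatorial argument, we obtain a $9$ approximation when distances may only be increased.
\end{abstract}

\section{Introduction}
Algorithms for clustering, similarity search and network design commonly rely on the triangle inequality.
Measured distances need not satisfy it, and so one would like to replace them by a nearby metric.
If most measurements are correct and a few are arbitrarily wrong, the natural metric to look for is the one that contradicts the fewest of them.

This objective is well understood when the output must have a tree structure.
Constant factor approximations are known for ultrametrics \cite{CFLM,CG} and for tree metrics \cite{Kip}.
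In the most basic case, where only the triangle inequality is required, no constant factor was known.

Minimizing the total error is much easier for general metrics, since it is a linear program.
One might expect its solutions to spread the effect of a few outliers over many pairs.
We show that this does not happen on any input.

\subsection{Problem Definitions}
Let $V$ be a set of $n$ elements.
A \emph{distance matrix} $D$ assigns a non-negative real to every pair in $\binom V2$, and we set $D(u,u)=0$.
It is a \emph{metric} if $D(u,w)\le D(u,v)+D(v,w)$ for all $u,v,w$.
Following \cite{CFLM,Kip}, distinct elements may be at distance $0$.
\emph{Directed} distance matrices and directed metrics are defined in the same way on ordered pairs, without requiring symmetry.

A \emph{concave loss} is a non-decreasing concave function $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$.
We write $\|A\|_\varphi=\sum_e\varphi(|A(e)|)$, where $e$ ranges over all pairs.
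The loss $\varphi(x)=x$ gives $\|A\|_1$.
The loss that equals $1$ for every $x>0$ gives $\|A\|_0$, the number of non-zero entries.
Other examples are $x^p$ for $0<p<1$, and the truncated error $\min\{x,t\}$.

\begin{definition}
An instance of $L_0$ Fitting Metrics is a distance matrix $D$ on $V$.
The task is to find a metric $M$ on $V$ that minimizes $\|M-D\|_0$.
We denote the minimum by $\OPT$.
\end{definition}

\begin{definition}
Increase-Only $L_0$ Fitting Metrics is the same problem with the additional requirement that $M(e)\ge D(e)$ for every pair $e$.
\end{definition}

\subsection{Previous work}
Brickell et al.\ \cite{BDST} studied fitting metrics in $L_p$ for $p\ge1$, where the problem is convex.
The $L_0$ problem was introduced by Gilbert and Jain \cite{GJ} and by Fan, Raichel and Van Buskirk \cite{FRV}.
Gilbert and Jain proposed $L_1$ minimization as a heuristic, by analogy with compressed sensing, and evaluated it experimentally.
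Fan et al.\ proved that both problems above are at least as hard to approximate as Vertex Cover, and gave $O(\OPT^{1/3})$ approximations.
They also showed that $L_0$ Fitting Metrics amounts to hitting all \emph{broken} cycles, those in which one distance exceeds the sum of the others.

Cohen-Addad, Fan, Lee and de Mesmay \cite{CFLM} obtained a randomized $O(\log n)$ approximation by pivoting.
For ultrametrics they achieved a constant, which Charikar and Gao \cite{CG} lowered to $5$.
Kipouridis \cite{Kip} transferred constant factors from ultrametrics to tree metrics.
For general metrics the best known factor is $O(\log\OPT)$, by the recent kernel of Bandyapadhyay et al.\ \cite{BLL}, who note that the existence of a constant factor approximation is open.

Two difficulties stand in the way.
\begin{itemize}
\item The analysis of pivoting is tight \cite{CFLM}. The algorithms that beat it for ultrametrics process a hierarchy of clusterings level by level, and a general metric has no such hierarchy.
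\item Broken cycles can be long. If distances are given on only some of the pairs, hitting these cycles is at least as hard as Multicut and Length-Bounded Cut \cite{FGR}. An analysis must therefore exploit the fact that all pairs are present.
\end{itemize}

\subsection{Our results}
We prove that any metric closest to $D$ in $L_1$ is a $5$ approximation for $L_0$ Fitting Metrics (Theorem~\ref{thm:main}).
No assumption is made on the number, position or size of the errors.
The guarantee holds for all concave losses at once, and also for directed distances.
As a consequence we get a $5$ approximation for Transitivity Editing, an NP-hard problem \cite{WKNU} for which we know of no earlier constant factor.
Section~\ref{sec:lower} shows that the $5$ in Theorem~\ref{thm:main} cannot be replaced by anything below $4$.

The dual of the $L_1$ program is a fractional packing of broken cycles.
By complementary slackness, it saturates every pair that an optimal metric changes.
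Its total weight is at most $\OPT$.
Hence it is enough to find an optimal packing whose cycles are short on average, and this is our main technical step.

Section~\ref{sec:comb} gives a second, independent route to a constant factor, based on bipartite matchings.
It yields a $9$ approximation for the increase-only problem, where the best factor we know of was $O(\OPT^{1/3})$.
It also shows that $\OPT$ is at most $27$ times the size of any maximal family of edge-disjoint broken triangles.
Tan and Teske \cite{TT} proved a bound of this kind with a factor depending on the range of the distances.

Some of our ingredients are standard.
Splitting a broken cycle along a chord goes back to \cite{FRV}.
The product form of maximum entropy distributions is a familiar tool in approximation algorithms, see e.g.\ \cite{AGM}.
Rerouting through cheapest two-edge paths is used for parameterized algorithms in \cite{BLL}, and our alternating path argument is in the spirit of Shapley's work on the assignment problem \cite{Sha}.

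\section{From disagreements to total error}
This section is devoted to our main theorem.

\begin{restatable}{theorem}{thmMain}\label{thm:main}
Let $D$ be a distance matrix, and let $M$ be any metric minimizing $\|M-D\|_1$.
For every metric $M^*$ and every concave loss $\varphi$,
\[\|M-D\|_\varphi\le 5\,\|M^*-D\|_\varphi .\]
The same holds for directed distance matrices and directed metrics.
\end{restatable}

We work with directed distances, and deduce the symmetric case at the end.
Thus in this section a pair is an ordered pair of distinct elements.

A \emph{cycle} is a sequence $C=(v_1,\dots,v_k)$ of $k=|C|\ge3$ distinct elements.
It \emph{uses} $k$ pairs: the \emph{top} pair $(v_1,v_k)$ and the \emph{bottom} pairs $(v_i,v_{i+1})$.
The other $k(k-3)/2$ pairs $(v_i,v_j)$ with $i<j$ are its \emph{chords}.
Its \emph{deficit} is
\[\delta_D(C)=D(v_1,v_k)-\sum_{i=1}^{k-1}D(v_i,v_{i+1}),\]
and it is \emph{broken} if the deficit is positive.
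A directed metric $N$ has no broken cycles, and therefore
\begin{equation}\label{eq:deficit}
\delta_D(C)\le\sum_{e\text{ used by }C}|D(e)-N(e)| .
\end{equation}

A \emph{packing} gives each broken cycle a weight $y(C)\ge0$, so that each pair $e$ has \emph{load} $\ell(e)=\sum_{C\text{ uses }e}y(C)$ at most $1$.
Its \emph{value} is $\sum_Cy(C)\delta_D(C)$.
Let $\dist(D)$ be the minimum of $\|N-D\|_1$ over directed metrics $N$.

The proof has three parts.
\begin{itemize}
\item We select a particular packing of maximum value. Its chords have full load, and its cycles can exchange parts with each other (Section~\ref{sec:canonical}).
\item We bound an entropy-like quantity from both sides, and conclude that the average cycle in this packing has length at most $5$ (Section~\ref{sec:short}).
\item We derive the theorem from linear programming duality (Section~\ref{sec:finish}).
\end{itemize}

\subsection{From optimal packings to canonical packings}\label{sec:canonical}
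Among the packings of maximum value, consider those that minimize the \emph{cost}
\[\sum_Cy(C)\,(2|C|-5).\]
Among these, let $y$ maximize the \emph{entropy} $\sum_Cy(C)(1-\ln y(C))$, where $0\ln0=0$.
Such a $y$ exists by compactness, and we call it the \emph{canonical} packing.
It is used only in the analysis.

A cycle is \emph{active} if $y(C)>0$.
Let $F(e)$ be the total weight of the active cycles that have $e$ as a chord.
The next lemma is where we use that every pair has a distance and a unit capacity.

\begin{lemma}\label{lem:chord}
If $F(e)>0$ then $\ell(e)=1$.
\end{lemma}
\begin{proof}
Suppose $e=(v_i,v_j)$ is a chord of an active cycle $C$ and $\ell(e)<1$.
Let $C_1=(v_i,\dots,v_j)$ and $C_2=(v_1,\dots,v_i,v_j,\dots,v_k)$.
Their deficits sum to that of $C$.
Since $|C_1|+|C_2|=k+2$, their costs per unit of weight sum to $2k-6$, and each is positive.

Decrease $y(C)$ by a small $\epsilon>0$, and add $\epsilon$ to the weight of each of $C_1,C_2$ that is broken.
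Only the load of $e$ can grow, so we still have a packing.
The value does not decrease and the cost strictly decreases, a contradiction.
\end{proof}

It is convenient to treat top and bottom pairs alike.
We view $C$ as the closed tour $v_1\to v_2\to\dots\to v_k\to v_1$.
It has $k$ \emph{steps}, and the step $v_k\to v_1$ is marked as the top step.
For distinct $u,v$ on $C$, the \emph{arc} $C[u,v]$ is the sequence of steps, including the mark, that leads from $u$ to $v$.
Its \emph{signature} is $(u,v,1)$ if it contains the top step, and $(u,v,0)$ otherwise.
We identify a single step with its signature.

Each pair $e=(u,v)$ owns two signatures, $e^0=(u,v,0)$ and $e^1=(v,u,1)$.
If $e$ is used by $C$ or is a chord of $C$, these are the signatures of the two arcs into which $u$ and $v$ cut $C$.
Let $b(\sigma)$ be the total weight of the cycles that have $\sigma$ as a step. Then
\[\ell(e)=b(e^0)+b(e^1).\]

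An arc of $C$ is \emph{proper} if at least two steps of $C$ lie outside it.
So the proper arcs of $C$ are its $k$ steps, together with two arcs for each chord.
Let $\cA(\sigma)$ be the set of arcs with signature $\sigma$ that occur as a proper arc of some active cycle.

\begin{lemma}\label{lem:exchange}
Let $\alpha$ be a proper arc of an active cycle $C$, and let $\sigma$ be its signature.
Replacing $\alpha$ by any $\alpha'\in\cA(\sigma)$ gives an active cycle.
In particular, the result has no repeated element.
\end{lemma}
\begin{proof}
Let $\alpha'\neq\alpha$ be a proper arc of the active cycle $C'$.
Exchanging $\alpha$ and $\alpha'$ turns $C$ and $C'$ into two closed tours $T$ and $T'$, which may repeat elements.
Each has at least three steps, exactly one of which is a top step.
So each consists of a top pair $(u,v)$ and a walk of bottom pairs from $u$ to $v$.
We define its deficit, cost and loads as for cycles, counting steps with multiplicity.
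Moving a small weight $\epsilon$ from $C,C'$ to $T,T'$ preserves the value, the cost and all loads.

Suppose $T$ is not a broken cycle.
Erase the loops of its bottom walk. This does not decrease the deficit, because $D\ge0$.
If the outcome is a broken cycle, it is strictly shorter than $T$, and we use it in place of $T$.
Otherwise the outcome is a cycle that is not broken, or the walk has shrunk to the single pair $(u,v)$.
In both cases $T$ has deficit at most $0$, and we discard it.
Treat $T'$ in the same way.
If at least one of $T,T'$ is not a broken cycle, we obtain a packing of no smaller value and strictly smaller cost, which is impossible.

Hence both are broken cycles, and the move gives a packing with the same value and cost.
The derivative of $x(1-\ln x)$ is finite for $x>0$ and tends to $+\infty$ as $x\to0$.
If $T$ or $T'$ had weight $0$, the move would increase the entropy.
So both are active.
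\end{proof}

\begin{lemma}\label{lem:product}
There are numbers $w(s)>0$ such that $y(C)=\prod_{s\in C}w(s)$ for every active cycle $C$, where the product is over the steps of $C$.
\end{lemma}
\begin{proof}
The numbers $b(s)$ determine the loads and the value.
They also determine the cost, since $\sum_Cy(C)|C|$ is the sum of all $b(s)$, and $\sum_Cy(C)$ is the sum of $b(s)$ over top steps.
Thus $y$ maximizes the entropy among all positive weightings of the active cycles with the same $b$.
By Lagrange multipliers, the gradient $(-\ln y(C))_C$ is a linear combination of the indicator vectors of the sets $\{C:s\in C\}$.
Exponentiating gives the claim.
\end{proof}

For an arc $\alpha$, let $w(\alpha)$ be the product of $w$ over its steps, and define
\[Z(\sigma)=\sum_{\alpha\in\cA(\sigma)}w(\alpha).\]
If $\alpha$ has signature $\sigma$, we also write $Z(\alpha)$ for $Z(\sigma)$.

\begin{lemma}\label{lem:Z}
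Let $e$ be a pair.
\begin{enumerate}
\item If $\sigma\in\{e^0,e^1\}$ and $b(\sigma)>0$, then $Z(\sigma)/w(\sigma)\ge1+F(e)$.
\item If $F(e)>0$, then $Z(e^0)Z(e^1)\ge1+F(e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $F=F(e)$ and let $\sigma\in\{e^0,e^1\}$.
A cycle has a proper arc with signature $\sigma$ exactly when it has $\sigma$ as a step or $e$ as a chord.
The active cycles of this kind have total weight $b(\sigma)+F$.
By Lemma~\ref{lem:exchange}, they are all the combinations of a member of $\cA(\sigma)$ with a member of some fixed set of complementary arcs.
By Lemma~\ref{lem:product}, those containing a given $\alpha\in\cA(\sigma)$ carry a fraction $w(\alpha)/Z(\sigma)$ of the total weight.

Taking $\alpha$ to be the single step $\sigma$ gives $Z(\sigma)/w(\sigma)=(b(\sigma)+F)/b(\sigma)$.
As $b(\sigma)\le1$, the first claim follows.

Now let $F>0$, and let $Z^+(\sigma)$ be the sum of $w(\alpha)$ over the $\alpha\in\cA(\sigma)$ with at least two steps.
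By the first paragraph, $Z^+(\sigma)/Z(\sigma)=F/(b(\sigma)+F)$.
In an active cycle with chord $e$, both arcs are proper, and replacing one by an arc with at least two steps leaves the other proper.
We can therefore replace the two arcs independently, which shows that $F=Z^+(e^0)Z^+(e^1)$.
Together with Lemma~\ref{lem:chord}, this gives
\[Z(e^0)Z(e^1)=\frac{(F+b(e^0))(F+b(e^1))}{F}\ge F+\ell(e)=F+1.\qedhere\]
\end{proof}

\subsection{From canonical packings to short cycles}\label{sec:short}
Here is the idea.
A cycle of length $k$ uses $k$ pairs and has about $k^2/2$ chords, all of full load.
If cycles are long, a typical chord is thus shared by many cycles.
Exchanging arcs between these cycles makes a random cycle very unpredictable.
But a cycle through a given step is essentially determined by its unordered set of elements, and this limits how unpredictable it can be.

Fix a step $s$ from $a$ to $a'$ with $b(s)>0$.
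Choose a random active cycle containing $s$, picking $C$ with probability $p_s(C)=y(C)/b(s)$.
Let $X_s(C)$ be the set of signatures of the arcs $C[a',v]$, where $v$ ranges over the $|C|-2$ elements of $C$ other than $a$ and $a'$.
Let $q_s(\sigma)$ be the probability that $\sigma\in X_s(C)$.
We define
\[R_s(C)=\frac{\prod_{\sigma\in X_s(C)}q_s(\sigma)}{p_s(C)},
\qquad
S=\sum_Cy(C)\sum_{s\in C}\ln R_s(C).\]
In this subsection, all sums over $C$ range over active cycles.

\begin{lemma}\label{lem:lower}
$\displaystyle S\ge\sum_Cy(C)\Big((1+\ln2)\,|C|\,(|C|-5)+4|C|\ln2\Big)$.
\end{lemma}
\begin{proof}
Let $C$ be active and $k=|C|$. Let $s$ be a step of $C$ from $a$ to $a'$, and let $v\notin\{a,a'\}$ be on $C$.
Denote by $\sigma$ and $\sigma'$ the signatures of $C[a',v]$ and $C[v,a]$.
Since a cycle has exactly one top step, $\sigma'$ is determined by $s$ and $\sigma$.
Each cycle counted in $q_s(\sigma)$ thus consists of $s$, a member of $\cA(\sigma)$ and a member of $\cA(\sigma')$.
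Conversely, applying Lemma~\ref{lem:exchange} twice shows that every such combination is active. Hence
\[b(s)\,q_s(\sigma)=w(s)\,Z(\sigma)\,Z(\sigma').\]
Multiply over the $k-2$ choices of $v$ and divide by $p_s(C)$. As $b(s)^{3-k}\ge1$, we get
\[R_s(C)\ge\frac{w(s)^{k-2}}{y(C)}\prod_{v}Z(C[a',v])\,Z(C[v,a]).\]
Next multiply over the $k$ steps $s$.
Each proper arc of $C$ appears twice, once for the step just before it and once for the step just after it.
By Lemmas~\ref{lem:product} and~\ref{lem:Z},
\[\prod_{s\in C}R_s(C)\ge\left(\frac{\prod_{\alpha\text{ proper arc of }C}Z(\alpha)}{\prod_{s\in C}w(s)}\right)^{2}\ge\prod_e(1+F(e))^2,\]
where $e$ ranges over the pairs used by $C$ and the chords of $C$.
Taking logarithms and summing with weights $y(C)$ gives
\[S\ge2\sum_e\big(\ell(e)+F(e)\big)\ln(1+F(e)).\]

Each term of this sum is at least $(1+\ln2)F(e)-(1-\ln2)\ell(e)$.
This is clear when $F(e)=0$.
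Otherwise $\ell(e)=1$, and it is the tangent inequality $x\ln x\ge(1+\ln2)x-2$ at $x=1+F(e)$.
Finally,
\[2\sum_eF(e)=\sum_Cy(C)\,|C|\,(|C|-3),\qquad \sum_e\ell(e)=\sum_Cy(C)\,|C|,\]
and $(1+\ln2)k(k-3)-2(1-\ln2)k=(1+\ln2)k(k-5)+4k\ln2$.
\end{proof}

For the upper bound we need an elementary inequality, which is verified in Appendix~\ref{app:ineq}.

\begin{restatable}{lemma}{lemIneq}\label{lem:ineq}
Let $h(k)=2^{9-k-20/k}$. For every $\lambda\ge0$,
\[\sum_{j\ge1}h(j+2)\frac{\lambda^j}{j!}\le16\exp(\lambda-3).\]
\end{restatable}

\begin{lemma}\label{lem:upper}
$\displaystyle S\le\sum_Cy(C)\Big((1+\ln2)\,|C|\,(|C|-5)+20\ln2\Big)$.
\end{lemma}
\begin{proof}
Fix a step $s$ from $a$ to $a'$ with $b(s)>0$.
We first show that $X_s$ is injective on the active cycles containing $s$.
Suppose $X_s(C)=X_s(C')$, so that $C$ and $C'$ have the same elements.
Traverse both from $a'$, and suppose that $u$ precedes $v$ in $C$, while $v$ precedes $u$ in $C'$.
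The arcs $C[a',v]$ and $C'[a',v]$ are proper and have the same signature.
Substituting the former for the latter in $C'$ gives a tour that visits $u$ twice, contradicting Lemma~\ref{lem:exchange}.
So the two orders agree.
The signatures then determine the position of the top step, and $C=C'$.

Let $\mathbb E$ denote expectation under $p_s$, and let $\lambda=\sum_\sigma q_s(\sigma)=\mathbb E|C|-2$.
The sum of $\prod_{\sigma\in X}q_s(\sigma)$ over all sets $X$ of $j$ signatures is at most $\lambda^j/j!$.
By injectivity and Lemma~\ref{lem:ineq},
\[\mathbb E\big[h(|C|)R_s(C)\big]=\sum_{C\ni s}h(|C|)\prod_{\sigma\in X_s(C)}q_s(\sigma)\le\sum_{j\ge1}h(j+2)\frac{\lambda^j}{j!}\le16\exp(\lambda-3).\]
Jensen's inequality now gives
\[\mathbb E\ln R_s(C)\le\lambda-3+4\ln2-\mathbb E\ln h(|C|)=\mathbb E\left[(1+\ln2)(|C|-5)+\frac{20\ln2}{|C|}\right].\]
Multiply by $b(s)$ and sum over $s$.
The left side becomes $S$.
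On the right side, each cycle $C$ is counted $|C|$ times with weight $y(C)$.
\end{proof}

The quadratic terms in Lemmas~\ref{lem:lower} and~\ref{lem:upper} are equal.
Cancelling them and dividing by $4\ln 2$ proves the following.

\begin{lemma}\label{lem:short}
Every directed distance matrix has a packing $y$ of maximum value with
\[\sum_e\ell(e)=\sum_Cy(C)\,|C|\le5\sum_Cy(C).\]
\end{lemma}

\subsection{From short cycles to few disagreements}\label{sec:finish}
The last ingredient is a routine application of duality, proved in Appendix~\ref{app:dual}.

\begin{restatable}{lemma}{lemDual}\label{lem:dual}
For every directed distance matrix $D$, the maximum value of a packing equals $\dist(D)$.
\end{restatable}

\thmMain*
\begin{proof}
We start with the directed case and the loss $\varphi(x)=\min\{x,t\}$, where $t>0$.
Let $H$ be the set of pairs with $|M^*(e)-D(e)|>t$.
Let $D'$ agree with $D$ on $H$ and with $M^*$ elsewhere, and put $\eta=\|D-D'\|_1$.
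Then
\[\|M^*-D\|_\varphi=t|H|+\eta.\]

Apply Lemma~\ref{lem:short} to $D'$, obtaining a packing $y$ with loads $\ell$.
Every cycle that is broken in $D'$ uses a pair of $H$.
Hence $\sum_Cy(C)\le|H|$, and so $\sum_e\ell(e)\le5|H|$.
Writing $x(e)=|M(e)-D(e)|$, we have
\begin{align*}
\sum_ex(e)=\dist(D)&\le\eta+\dist(D')&&\text{(triangle inequality)}\\
&=\eta+\sum_Cy(C)\,\delta_{D'}(C)&&\text{(Lemma~\ref{lem:dual})}\\
&\le\eta+\sum_e\ell(e)\,|D'(e)-M(e)|&&\text{(by \eqref{eq:deficit})}\\
&\le2\eta+\sum_e\ell(e)\,x(e)&&(\ell\le1)\\
&\le2\eta+5t|H|+\sum_e\max\{x(e)-t,0\}.
\end{align*}
Moving the last sum to the left gives $\|M-D\|_\varphi\le5t|H|+2\eta\le5\|M^*-D\|_\varphi$.

Now let $\varphi$ be any concave loss.
Let $t_1<\dots<t_m$ be the positive values taken by $|M-D|$ and $|M^*-D|$, and let $t_0=0$.
The slopes $r_i=(\varphi(t_i)-\varphi(t_{i-1}))/(t_i-t_{i-1})$ are non-negative and non-increasing.
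With $r_{m+1}=0$, we have
\[\varphi(x)=\sum_{i=1}^m(r_i-r_{i+1})\min\{x,t_i\}\qquad\text{for }x\in\{t_0,\dots,t_m\}.\]
So the inequality for $\varphi$ is a non-negative combination of inequalities already proved.

Finally, let $D$ be symmetric, and view all matrices as directed. This doubles both sides of the claim.
For a directed metric $N$, the average of $N$ and its transpose is a metric, and by convexity it is no further from $D$ in $L_1$.
Therefore a closest metric is also a closest directed metric, and the directed case applies.
\end{proof}

\begin{corollary}\label{cor:main}
$L_0$ Fitting Metrics and its directed version have deterministic polynomial time $5$ approximations.
\end{corollary}
\begin{proof}
Minimizing $\|M-D\|_1$ is a linear program with $O(n^2)$ variables and $O(n^3)$ constraints.
\end{proof}

If $D$ is strictly positive, we can make the output strictly positive too.
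Keep the pairs on which $M=D$, take the shortest path distances of the resulting graph, and truncate them at $\max_eD(e)$.
This metric still agrees with $D$ on all the kept pairs.

In Transitivity Editing we are given a directed graph, and we must make it transitive by inserting and deleting as few edges as possible.

\begin{corollary}
Transitivity Editing has a deterministic polynomial time $5$ approximation.
\end{corollary}
\begin{proof}
Encode a directed graph by the matrix that is $0$ on edges and $1$ on non-edges.
Transitive graphs are encoded by directed metrics.
Let $D$ encode the input, and compute $M$ by Corollary~\ref{cor:main}.
Then $\|M-D\|_0$ is at most $5$ times the optimal number of edits.
The pairs with $M(e)=0$ form a transitive graph, which differs from the input only where $M$ differs from $D$.
\end{proof}

\section{A lower bound for $L_1$ minimization}\label{sec:lower}
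From now on distances are symmetric and pairs are unordered.
Cycles, their top and bottom pairs, and their deficits are defined as before.

The following instance shows that our analysis loses little.
Almost all of its pairs are partitioned into broken cycles of length $4$, and it suffices to repair roughly one pair in each.

\begin{theorem}
Theorem~\ref{thm:main} is false if $5$ is replaced by a constant smaller than $4$, even for $L_0$.
\end{theorem}
\begin{proof}
Let $V=\{1,\dots,2q\}$ and $M(i,j)=2|i-j|$.
Let $D(i,j)$ be $|i-j|$, $2|i-j|$ or $3|i-j|$, according as $|i-j|$ is less than, equal to or greater than $q$.

The cycles $(i,j,i+q,j+q)$ with $1\le i<j\le q$ partition the $4\binom q2$ pairs on which $M\ne D$.
Each of them has deficit $0$ in $M$. Moreover $D>M$ on its top pair, and $D<M$ on its bottom pairs.
Their deficits in $D$ therefore sum to $\|M-D\|_1$.
By \eqref{eq:deficit}, $M$ is a closest metric to $D$ in $L_1$.

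On the other hand, the metric $|i-j|$ disagrees with $D$ on only $\binom q2+q$ pairs.
The ratio tends to $4$ as $q$ grows.
\end{proof}

\section{From short broken cycles to all broken cycles}\label{sec:comb}
A set of pairs that hits all short broken cycles may miss long ones \cite{FRV,CFLM}.
We show that it can be extended to hit all of them, while growing by only a constant factor.
This gives the following result.

\begin{restatable}{theorem}{thmComb}\label{thm:comb}
Increase-Only $L_0$ Fitting Metrics has a deterministic polynomial time $9$ approximation.
Moreover, if some maximal family of edge-disjoint broken triangles of $D$ has size $\nu$, then the optimum of $L_0$ Fitting Metrics satisfies $\nu\le\OPT\le27\nu$.
\end{restatable}

Let $H$ be a set of pairs, let $H(a)=\{c:\{a,c\}\in H\}$, and let $\Delta=\max_eD(e)$.
Let $W$ be the matrix equal to $\Delta$ on $H$ and to $D$ elsewhere, and let
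\[W_2(u,v)=\min_{x\in V}\big(W(u,x)+W(x,v)\big).\]

\begin{lemma}\label{lem:matching}
Let $\rho$ be a distance matrix such that $W(a,c)\le W(a,b)+\rho(b,c)$ for all $b\in V$ and all pairs $\{a,c\}\notin H$.
In polynomial time we can find a set $X$ of at most $2|H|$ pairs such that, for all pairs $\{a,b\},\{c,d\}\notin X$,
\[W_2(a,d)\le W(a,b)+\rho(b,c)+W(c,d).\]
\end{lemma}
\begin{proof}
For each $a$, use minimum cost bipartite matching to find an injection $\mu_a:H(a)\to V\setminus\{a\}$ minimizing
\[\sum_{c\in H(a)}\big(W(a,\mu_a(c))+\rho(\mu_a(c),c)\big).\]
Let $X$ consist of all pairs $\{a,\mu_a(c)\}$. Clearly $|X|\le2|H|$.

Fix $a$ and $d$, and define $g(b,c)=W_2(a,d)-W(a,b)-\rho(b,c)-W(c,d)$.
If $c\notin H(a)$, then $W(a,c)\le W(a,b)+\rho(b,c)$, and so $g(b,c)\le0$.
By symmetry we conclude that
\begin{equation}\label{eq:g}
g(b,c)>0\quad\Longrightarrow\quad c\in H(a)\ \text{ and }\ b\in H(d).
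\end{equation}

Suppose that $\{a,b_0\},\{c_0,d\}\notin X$ and $\gamma=g(b_0,c_0)>0$.
Define $b_{i+1}=\mu_a(c_i)$ and $c_{i+1}=\mu_d(b_{i+1})$ for as long as possible.
The maps are injective, $b_0$ is not in the image of $\mu_a$, and $c_0$ is not in the image of $\mu_d$.
Hence the $b_i$ are distinct, and so are the $c_i$.
Put
\[P_j=\sum_{i=1}^jg(b_i,c_{i-1}),\qquad Q_j=\sum_{i=1}^jg(b_i,c_i).\]
If $b_{j+1}$ is defined, we may modify $\mu_a$ to send $c_i$ to $b_i$ for $0\le i\le j$.
It remains injective, so optimality gives $P_{j+1}\ge\gamma+Q_j$.
If $c_j$ is defined, we may likewise modify $\mu_d$ to send $b_i$ to $c_{i-1}$ for $1\le i\le j$, which gives $Q_j\ge P_j$.

By \eqref{eq:g}, $b_1$ is defined.
Whenever $b_{j+1}$ is defined, we have $g(b_{j+1},c_j)=P_{j+1}-P_j\ge\gamma$, so $c_{j+1}$ is defined by \eqref{eq:g}.
Then $g(b_{j+1},c_{j+1})=Q_{j+1}-Q_j\ge P_{j+1}-Q_j\ge\gamma$, so $b_{j+2}$ is defined.
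The sequence never ends, which contradicts the finiteness of $V$.
\end{proof}

\begin{lemma}\label{lem:extend}
If $H$ hits every broken cycle of length at most $4$, then in polynomial time we can find $H'\supseteq H$ with $|H'|\le3|H|$ such that every path from $u$ to $v$ avoiding $H'$ has $D$-length at least $W_2(u,v)$.
In particular, $H'$ hits every broken cycle.
\end{lemma}
\begin{proof}
Let $\{a,c\}\notin H$, and consider a walk from $a$ to $c$ with at most three edges.
If it uses $H$, its $W$-length is at least $\Delta$.
Otherwise its length is at least $D(a,c)$, by the assumption on $H$.
So Lemma~\ref{lem:matching} applies with $\rho=W_2$. Let $H'=H\cup X$.

We prove the bound by induction on the number of edges of a path $v_0,\dots,v_m$ avoiding $H'$.
For $m\le2$ it holds by the definition of $W_2$.
For $m\ge3$, Lemma~\ref{lem:matching} gives
\[W_2(v_0,v_m)\le D(v_0,v_1)+W_2(v_1,v_{m-1})+D(v_{m-1},v_m),\]
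and we apply the induction hypothesis to the middle term.
The last claim follows since $W_2(u,v)\ge D(u,v)$ for $\{u,v\}\notin H$, by the first paragraph.
\end{proof}

\thmComb*
\begin{proof}
For a set of pairs $H'$, let $M_{H'}$ be the shortest path metric of the pairs outside $H'$, with lengths $D$, truncated at $\Delta$.
If $H'$ hits every broken cycle, then $M_{H'}$ agrees with $D$ outside $H'$.

For the first claim, greedily choose a maximal family of broken cycles of length at most $4$ whose sets of bottom pairs are disjoint.
Let $H$ be the set of all their bottom pairs.
An increase-only solution must change a bottom pair of every broken cycle, so $|H|$ is at most $3$ times the optimum.
By maximality, $H$ contains a bottom pair of every broken cycle of length at most $4$.
In particular $W_2\ge D$ on all pairs, including those of $H$.
For the set $H'$ of Lemma~\ref{lem:extend} we thus have $M_{H'}\ge D$, and $M_{H'}$ has at most $3|H|$ disagreements.

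For the second claim, $\nu\le\OPT$ is clear.
Let $H$ consist of the $3\nu$ pairs of the family, so that $H$ hits every broken triangle.
Then Lemma~\ref{lem:matching} applies with $\rho=W$, and $W_2\ge D$ outside $H$.
If a cycle $(a,b,c,d)$ avoids $H\cup X$, then
\[D(a,d)\le W_2(a,d)\le D(a,b)+D(b,c)+D(c,d).\]
So $H\cup X$ has at most $9\nu$ pairs and hits every broken cycle of length at most $4$.
Applying Lemma~\ref{lem:extend} to it gives at most $27\nu$ pairs that hit every broken cycle.
\end{proof}

\appendix
\section{From total error to packings}\label{app:dual}
\lemDual*
\begin{proof}
By linear programming duality, the maximum value of a packing is the minimum of $\sum_ex(e)$ over all $x\ge0$ satisfying
\[\sum_{e\text{ used by }C}x(e)\ge\delta_D(C)\]
for every broken cycle $C$. For the other cycles this inequality holds trivially.
By \eqref{eq:deficit}, $x=|D-N|$ is feasible for every directed metric $N$, so the minimum is at most $\dist(D)$.

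Conversely, let $x$ be feasible, and let $N$ be the directed shortest path metric of the lengths $D+x$.
Then $N\le D+x$.
A simple path from $u$ to $v$ with at least two edges is the bottom of a cycle with top $(u,v)$.
By feasibility, its $(D+x)$-length is at least $D(u,v)-x(u,v)$.
The path with one edge satisfies the same bound.
Hence $|N-D|\le x$, and $\dist(D)\le\sum_ex(e)$.
\end{proof}

\section{An elementary inequality}\label{app:ineq}
\lemIneq*
\begin{proof}
Let $c=16\exp(-3)>0.796$.
We have $h(k)=2^{-(k-4)(k-5)/k}$, which is decreasing for $k\ge5$, and
\[h(3)<0.63,\quad h(4)=h(5)=1,\quad h(6)<0.794,\quad h(7)<0.553,\quad h(8)<0.354 .\]
The right side minus the left side equals $c+\sum_{j\ge1}(c-h(j+2))\lambda^j/j!$.
Only the terms $j=2$ and $j=3$ can be negative, and the difference is at least
\[\big(0.79+0.0006\lambda^6-0.105\lambda^2\big)+\big(0.16\lambda+0.002\lambda^5-0.035\lambda^3\big).\]
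Both brackets are non-negative, by the inequality of arithmetic and geometric means:
\begin{align*}
0.395+0.395+0.0006\lambda^6&\ge3\,(0.395^2\cdot0.0006)^{1/3}\lambda^2\ge0.13\lambda^2,\\
0.16\lambda+0.002\lambda^5&\ge2\sqrt{0.00032}\,\lambda^3\ge0.035\lambda^3.\qedhere
\end{align*}
\end{proof}

\end{document}
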